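\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{const}[defi]{Construction}
\newtheorem{expl}[defi]{Example}
\theoremstyle{plain}
\newtheorem{mainthm}{Main Theorem}
\newtheorem{pro}[defi]{Proposition}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lmm}[defi]{Lemma}

\newcommand{\Sg}{{\mathbb S}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Map}{{\mathrm{Map}}}
\newcommand{\Imm}{{\mathrm{Imm}}}
\newcommand{\Bimod}{{\mathrm{Bimod}}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
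\DeclareMathOperator{\Int}{int}

\title{Convergence of the functor calculus tower\\ for maps avoiding a multisingularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the manifold calculus tower of the space of smooth maps $M^m\to N^n$ avoiding a closed contact-invariant multisingularity converges whenever $n-m\geq 2$. The single exception is the case of embeddings, where we need $n-m\geq 3$. In particular the tower for immersions without $\ell$-fold points, $\ell\geq 3$, converges in every codimension $\geq 2$, and the Ducoulombier--Turchin deloopings of these towers are deloopings of the mapping spaces themselves. The argument uses neither surgery nor pseudoisotopy theory, and as a by-product gives a new proof of the Goodwillie--Klein--Weiss theorem. We also show that contact invariance cannot be dropped: for immersions without self-tangencies the tower fails to converge in arbitrarily high codimension.
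\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The convergence problem for non-singular mapping spaces}

The manifold calculus of Goodwillie and Weiss \cite{Weiss,GW} approximates a space of smooth maps $M^m\to N^n$ by a tower, whose $k$-th stage is assembled from maps defined near at most $k$ points of $M$. Its fundamental theorem, due to Goodwillie, Klein and Weiss \cite{GW,GK15}, says that for embeddings the tower converges when $n-m\geq 3$.

The tower is defined just as well for the space of maps avoiding any multisingularity $\Sg$. The basic example is the space $\Imm^{(\ell)}(M,N)$ of \emph{non-$\ell$-equal immersions}, those with fewer than $\ell$ points in each fibre. For maps of discs, Ducoulombier and Turchin \cite{DT} produced an explicit $m$-fold delooping of the tower for every closed $\Sg$. They pointed out that nothing was known about its convergence, even for non-$\ell$-equal immersions with $\ell\geq 3$, and they expected convergence beyond the range of Vassiliev's theory of discriminants \cite{Vassiliev}; see \cite[Section~1.1]{DT}. The methods used for embeddings are not available here. There is no isotopy extension theorem, so restriction maps are not fibrations, and the complement of the image changes its homotopy type along a path.

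In this paper we solve the problem in codimension $\geq 2$ for all multisingularities that are conditions on the fibres of a map, apart from embeddings in codimension two. We also show that for a general multisingularity no bound on the codimension guarantees convergence.

Throughout, $M$ is a compact smooth $m$-manifold, $N$ is a smooth $n$-manifold, and
\[
n-m\geq 2 .
\]
Both may have boundary. We fix a neat embedding $f_0$ of a neighbourhood of $\partial M$ in $N$. All maps to $N$ are smooth, equal $f_0$ near $\partial M$, and send interior points to interior points. In a compact family the neighbourhood of $\partial M$ is the same for all members. (For discs the requirement on interior points does not affect weak homotopy types: extend by the standard inclusion and rescale.)

\subsection{Contact multisingularities}

The \emph{local algebra} of a map $f$ at a point $x$ is
\[
Q_x(f)=C^\infty_x(M)\big/\bigl(f^*\mathfrak m_{f(x)}\bigr),
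\]
the ring of germs at $x$ modulo the ideal generated by the equations of the fibre through $x$. It equals $\R$ if and only if $df_x$ is injective. In that case $x$ is called \emph{regular}, and otherwise \emph{singular}.

\begin{defi}\label{d:contact}
Let $\Sg$ be a class of commutative $\R$-algebras, closed under isomorphism and not containing $\R$. A non-empty finite subset $C$ of a fibre of $f$ is \emph{bad} if $\prod_{x\in C}Q_x(f)\in\Sg$. The map $f$ \emph{avoids $\Sg$ on} a set $B$ if $B$ contains no bad set. We call $\Sg$ a \emph{contact multisingularity} if it is closed in the following sense: whenever $f$ avoids $\Sg$ on a compact set $B$, all maps sufficiently $C^\infty$-close to $f$ avoid $\Sg$ on a fixed neighbourhood of $B$.

The \emph{order} of $\Sg$ is the largest $\lambda\in\{2,3,4\}$ such that $\R^i\notin\Sg$ for $1\leq i<\lambda$.
\end{defi}

The name comes from Mather's contact equivalence. The order is used only through the following property:
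\begin{equation}\label{eq:order}
\text{a bad set contains a singular point or has at least $\lambda$ elements.}
\end{equation}

\begin{expl}
If $\Sg$ consists of the local algebras other than $\R$, the maps avoiding it are the immersions. Adding $\R^\ell$ gives the non-$\ell$-equal immersions, with $\lambda=\min(\ell,4)$.
\end{expl}

\begin{expl}
The algebras of dimension $\geq\ell$ define the maps whose fibres have fewer than $\ell$ points counted with multiplicity. One may also bound the corank, or mix the two kinds of conditions. For instance, forbidding the algebras of dimension $\geq 3$ other than the $\R^i$ allows all intersections of regular sheets, and allows a singular point only if its algebra is $\R[x]/x^2$ and it is alone in its fibre.
\end{expl}

\begin{expl}\label{ex:emb}
If $\lambda=2$, double points are forbidden. A singular point can be perturbed so as to create a double point arbitrarily near it, so by closedness singular points are forbidden too. Thus order two occurs only for injective immersions, that is, for embeddings when the source is compact.
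\end{expl}

For an open set $U\subset M$ containing $\partial M$, let $F(U)=\Map^\Sg_\partial(U,N)$ be the space of maps avoiding $\Sg$. As usual $T_kF(U)$ is the homotopy limit of $F(U')$ over the open sets $U'\subset U$ consisting of a collar of $\partial M$ and at most $k$ disjoint discs, and $T_\infty F=\holim_kT_kF$.

\subsection{Convergence of the tower: Main Theorem~\ref{th:main}}

Put
\begin{equation}\label{eq:c}
c_k(d)=3-n+k\left(n-d-\tfrac4\lambda\right).
\end{equation}
For real $c$, the words $c$-connected and $c$-cartesian mean $\lceil c\rceil$-connected and $\lceil c\rceil$-cartesian.

\begin{mainthm}\label{th:main}
Let $\Sg$ be a contact multisingularity of order $\lambda$. Let $U$ be the interior in $M$ of a compact codimension zero submanifold obtained from a collar of $\partial M$ by attaching handles of index $\leq d$, where $d\leq m$ and $n-d>4/\lambda$. Then for all $k\geq 1$ the map
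\[
\Map^\Sg_\partial(U,N)\longrightarrow T_k\Map^\Sg_\partial(U,N)
\]
is $c_{k+1}(d)$-connected. In particular
\[
\Map^\Sg_\partial(M,N)\simeq T_\infty\Map^\Sg_\partial(M,N)
\]
for every $\Sg$ if $n-m\geq 3$, and for every $\Sg$ that does not define embeddings if $n-m=2$.
\end{mainthm}

Together with \cite{DT} this deloops the mapping spaces themselves. Let $\calB_m$ be the little discs operad and $\calB_n^{(\ell)}$ the bimodule of non-$\ell$-overlapping discs. Let $\overline{\Imm}{}^{(\ell)}_\partial$ be the homotopy fibre of $\Imm^{(\ell)}_\partial\to\Imm_\partial$ over the standard inclusion.

\begin{thm}\label{th:deloop}
For a contact multisingularity $\Sg$ of order $\lambda$ with $n-m>4/\lambda$, one has
\[
\Map^\Sg_\partial(D^m,D^n)\simeq\Omega^m\Bimod^h_{\calB_m}\bigl(\calB_m,\Map^\Sg(\sqcup_\bullet D^m,D^n)\bigr).
\]
For all $\ell\geq 3$ and $n-m\geq 2$, one has
\[
\overline{\Imm}{}^{(\ell)}_\partial(D^m,D^n)\simeq\Omega^m\Bimod^h_{\calB_m}\bigl(\calB_m,\calB_n^{(\ell)}\bigr).
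\]
\end{thm}

Here is a consequence whose statement does not involve the tower.

\begin{thm}\label{th:finite}
Let $M$ be closed, $\ell\geq 3$ and $n-m\geq 2$. At every basepoint, the fundamental group of $\Imm^{(\ell)}(M,\R^n)$ is polycyclic and its higher homotopy groups are finitely generated.
\end{thm}

For $\lambda=2$, Main Theorem~\ref{th:main} is the Goodwillie--Klein--Weiss theorem for $m\leq n-2$, with the same estimate \cite[Corollary~2.5 and Fact~5.1]{GW}. In this case only the proof is new. The original one combines multiple disjunction for concordance embeddings \cite{G90} and for Poincar\'e embeddings \cite{GK08} by means of surgery \cite{GK15}. None of these is used below. For conditions on a single point the theorem is an $h$-principle, and many such are known; see for instance \cite{Ando}.

For non-$\ell$-equal immersions with $\ell\geq3$, the first $\ell$ stages of the tower were studied by Schreiner, \v Sar\v cevi\'c and Voli\'c \cite{SSV}. Arone and \v Sar\v cevi\'c \cite{AS} showed that the layers of the \emph{homological} tower for $N=\R^n$ become highly connected when $n-m\geq2$ and $(\ell-1)n-\ell m\geq 2$; this does not identify the limit. The number $(\ell-1)n-\ell m$ is the expected codimension of the discriminant. In our theorem it may be arbitrarily negative.

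For PL maps of complexes, the question of existence of maps without $\ell$-fold points was treated in a metastable range by Mabillard and Wagner \cite{MW} and by Skopenkov \cite{Skopenkov}. That $\ell\geq3$ behaves better than $\ell=2$ in codimension two was discovered by Avvakumov, Mabillard, Skopenkov and Wagner \cite{AMSW}, in the case where the $\ell$-fold points are isolated.

We do not claim that the estimate \eqref{eq:c} is optimal for $\lambda>2$, and we prove nothing in codimension less than two.

\subsection{Self-tangencies: Main Theorem~\ref{th:tangency}}

Among the multisingularities named in \cite{DT} is self-tangency. It is not a contact multisingularity, because the algebra of a double point of an immersion is $\R^2$ whether or not the sheets are transverse.

\begin{mainthm}\label{th:tangency}
Let $m\geq 2$, and for $U\subset D^m$ let $F(U)$ be the space of immersions $U\to D^{2m}$, standard near $\partial D^m$, any two sheets of which meet transversely. Then $F(D^m)\to T_\infty F(D^m)$ is not a weak equivalence.
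\end{mainthm}

\subsection{Idea of the proof}

By the handle induction of \cite{GW}, one has to show that certain $k$-cubes are highly cartesian. This amounts to deforming a family of maps parametrized by a cube $I^k$, and we do so by letting the parameter depend on the point being mapped. There are two steps.

The first step (Section~\ref{s:loc}) treats one parameter. Given a homotopy $g_s$ and a function $\sigma$ on the \emph{target}, define a new map implicitly by $g'(x)=g_{\sigma(g'(x))}(x)$. Each fibre of $g'$ is then a fibre of some $g_s$, with the same algebra. The equation has a unique solution if $\sigma$ varies slowly along the tracks $s\mapsto g_s(x)$. In codimension $\geq3$ the tracks generically fall into finite clusters, and we show that slowly varying functions separate the clusters. In codimension two the clusters need not be finite. However, if double points are allowed, ordinary crossings of two tracks can be ignored, and finiteness is restored.

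The second step (Section~\ref{s:disj}) applies this to the $k$ parameters in turn. The resulting families are very steep and we make no attempt to describe them. Instead we show that a failure of the process would produce a finite graph of coincidences for the \emph{original} family, and we exclude this graph by counting dimensions.

Changing time along a homotopy goes back to Zeeman's sunny collapsing \cite{Zeeman}, which was used by Goodwillie for concordance embeddings \cite{G90} and by Melikhov for link maps and doodles \cite{Melikhov}. Moving one coordinate of a cube at a time is in the spirit of the general position part of Goodwillie's proof of the higher Blakers--Massey theorem \cite[Section~2]{G92}; compare also \cite{GM}. Lemma~\ref{l:cutoff} is a variant of the standard constructions of time functions; see \cite{FS}.

\section{Families and general position}\label{s:gp}

In this section we fix the conventions for Sections~\ref{s:loc} and~\ref{s:disj} and state the form of transversality that we use. We assume $d\leq m$ and $n-d>4/\lambda$. Thus $n-d\geq 2$, and $n-d\geq 3$ if $\lambda=2$.

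\subsection{Spines and families}

Realize the interiors $M^\circ$ and $N^\circ$ as closed real analytic submanifolds of Euclidean spaces. Distances are measured in fixed Riemannian metrics on $M$ and $N$, and products carry the maximum metric. A \emph{spine} is a compact set $K\subset M$ such that $K\setminus\partial M$ is subanalytic of dimension $\leq d$. Until the end of Section~\ref{s:disj}, maps need only be defined on a fixed open neighbourhood of $K\cup\partial M$, which we still denote by $M$.

Compact subanalytic sets, and restrictions to them of analytic maps, are definable in the o-minimal structure $\R_{\mathrm{an}}$. We use two facts about this structure.
\begin{itemize}
\item A definable set can be partitioned into finitely many definable cells, which are analytic submanifolds, in such a way that finitely many given definable maps are analytic on each cell \cite{DM}.
\item For a closed definable equivalence relation on a compact definable set, there is a continuous definable map to a Euclidean space whose non-empty fibres are the equivalence classes \cite[Chapter~10, (2.15)]{vdD}.
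\end{itemize}

Let $P$ be a product of closed discs. A \emph{family} is a smooth map $g\colon P\times M\to N$ whose members $g_p$ satisfy our boundary conventions. We tacitly extend it slightly beyond $P$. A \emph{perturbation} is a $C^\infty$-small change supported in a compact subset of $P\times M^\circ$. It is joined to $g$ by a path of perturbations. The family \emph{avoids $\Sg$ on} $E\subset P\times M$ if each $g_p$ avoids $\Sg$ on the slice of $E$ over $p$.

\begin{lmm}\label{l:open}
If $g$ avoids $\Sg$ on a compact set $E$, then $g$ and all its sufficiently small perturbations avoid $\Sg$ on a fixed neighbourhood of $E$.
\end{lmm}

\begin{proof}
Within a compact part of $M$, a point close to $\partial M$ is regular and alone in its fibre, so it belongs to no bad set. Elsewhere apply Definition~\ref{d:contact} to the slices and use the compactness of $P$.
\end{proof}

\subsection{Counting unknowns and equations}

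A \emph{system} consists of a manifold $\Omega$ of unknowns, a smooth map from $\Omega$ to the space of $p$-tuples of distinct points of $P\times M^\circ$, and $e$ equations on the $h$-jets of a map at these points. The equations depend smoothly on $\omega\in\Omega$, and for each fixed $\omega$ they must be independent, that is, given by a submersion on the space of jets. They may be given locally, in countably many charts. The \emph{expected dimension} of the system is $\dim\Omega-e$.

\begin{lmm}\label{l:generic}
Let $K'\subset M^\circ$ be compact, and consider countably many systems of negative expected dimension with $p$ and $h$ bounded. Every family has arbitrarily small perturbations which are analytic near $P\times K'$ and for which no system has a solution with all its points in $P\times K'$. The same holds for maps to $N\times\R$.
\end{lmm}

\begin{proof}
Let $\nu$ be the analytic retraction of a tubular neighbourhood onto $N^\circ$. On a compact neighbourhood of $P\times K'$ approximate $g$ by $\nu\circ\phi$, where $\phi$ is a polynomial map between the ambient Euclidean spaces. Polynomials $\psi$ of a sufficiently large fixed degree realize arbitrary $h$-jets at any $p$ distinct points. So the pairs $(\psi,\omega)$, with $\psi$ small and $\omega$ a solution for $\nu\circ(\phi+\psi)$, form a manifold of dimension smaller than that of the space of $\psi$'s. Almost every $\psi$ therefore admits no solution. Patch $\nu\circ(\phi+\psi)$ with $g$ by a fixed cut-off function.
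\end{proof}

In applications we partition a spine into cells and treat each choice of cells as a separate system. A point of a spine thus costs at most $d$ unknowns. Similarly, stratifying by rank, the non-injectivity of a linear map $\R^a\to\R^n$ gives at least $n-a+1$ equations.

\section{Localization of a homotopy}\label{s:loc}

The goal of this section is to run a homotopy to its end on most of a spine, while keeping it stationary on a prescribed subset and creating no new bad sets.

Let $K$ be a spine, $I=[0,1]$, $P=I\times R$, and
\[
L=\dim R+n .
\]
For a family $g$ and $r\in R$, write $g^r(t,x)=g(t,r,x)$ and $\dot g^r=\partial g^r/\partial t$. The \emph{track} of $(r,x)$ is $\{r\}\times g^r(I\times\{x\})\subset R\times N$. For a compact set $A\subset R\times K$, let $A^{[1]}$ be the compact set of points of $R\times K$ whose track meets the track of a point of $A$, and put $A^{[i+1]}=(A^{[i]})^{[1]}$.

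\begin{pro}\label{p:loc}
Let $g$ be a family and $A\subset R\times(K\setminus\partial M)$ a compact set. After an arbitrarily small perturbation of $g$, the following holds. For every open neighbourhood $O$ of $A^{[L]}$ in $R\times K$ there are functions $\tau_u\colon I\times R\times M\to I$, $u\in[0,1]$, smooth in all variables, such that
\begin{itemize}
\item[(a)] $\tau_0(t,r,x)=t$ and $\tau_u(t,r,x)\geq t$;
\item[(b)] $\tau_u(t,r,x)=t$ if $(r,x)\in A$;
\item[(c)] $\tau_1(t,r,x)=1$ if $(r,x)\in(R\times K)\setminus O$;
\item[(d)] if $C\subset K$ is bad for the map $x\mapsto g^r(\tau_u(t,r,x),x)$, then $\tau_u(t,r,-)$ takes a single value $s$ on $C$, and $C$ is bad for $g^r(s,-)$.
\end{itemize}
\end{pro}

It is essential that $L$ does not depend on $g$. We assume $K\subset M^\circ$ until the last paragraph of the section, and fix a partition of $K$ into cells.

\subsection{Clusters}

Call $(r,y)\in R\times N$ \emph{special} if the set $\{z\in I\times K: g^r(z)=y\}$ has at least $\lambda$ elements, or contains a point at which $g^r\colon I\times M\to N$ is not an immersion. The set $\Sigma$ of special pairs is compact, since distinct points of a fibre can collide in a limit only where $g^r$ is not an immersion. Let $\Sigma_r\subset N$ be its slice over $r$.

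Two points of $K$ are \emph{linked} over $r$ if their tracks meet in a point of $\Sigma$. The classes of the equivalence relation generated by links are the \emph{clusters} over $r$.

\begin{lmm}\label{l:clusters}
After an arbitrarily small perturbation, $g$ is analytic near $P\times K$ and the following hold for every $r\in R$.
\begin{itemize}
\item[(i)] The fibres of $g^r|_{I\times K}$ have at most $L$ points.
\item[(ii)] Any two points of a cluster are joined by a sequence of at most $L$ links.
\item[(iii)] Let $y(v)$ be an immersed analytic arc in $N$. Let $z_i(v)=(t_i(v),x_i(v))$, $1\leq i\leq p$, be analytic arcs in $I\times K$, pairwise distinct for every $v$, with each $x_i$ contained in one cell. Suppose that
\begin{equation}\label{eq:arc}
g^r(z_i(v))=y(v)\ \text{ for all $i$},\qquad y'(v)=\sum_ia_i(v)\,\dot g^r(z_i(v)),
\end{equation}
with analytic functions $a_i$. Then one of the arcs $x_i$ is constant.
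\end{itemize}
\end{lmm}

\begin{proof}
We apply Lemma~\ref{l:generic} to the following systems.

(i) A fibre with $L+1$ points gives a system of expected dimension at most
\[
\dim R+(L+1)(d+1)-Ln=L-(L+1)(n-d-1)<0 .
\]

(ii) If the claim fails, there is a shortest sequence of links $x_0,\dots,x_{L+1}$ between its endpoints. The points $x_i$ are distinct, and so are the special values $y_1,\dots,y_{L+1}$ at which consecutive tracks meet, since otherwise the sequence could be shortened. The pair $(r,x_0)$ costs at most $\dim R+d$ unknowns. The $i$-th link adds the point $x_i$, two times, and $n$ equations. It lowers the expected dimension by at least $n-d-2$, which is positive if $\lambda=2$.

If $\lambda\geq3$, we use that $y_i$ is special. Either its fibre has a third point, which adds at most $d+1$ unknowns and $n$ equations, or $g^r$ is not an immersion at one of the two points, which adds at least $n-m$ equations. So in all cases each link lowers the expected dimension by at least one. Different links involve different points of $I\times K$, so the equations are independent. The expected dimension is at most $\dim R+d-(L+1)<0$.

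(iii) By (i) we may assume $p\leq L$. If no $x_i$ is constant, then all $x_i'$ are non-zero at some time, say $v=0$. Choose a chart on $N$ and reparametrize the arcs so that the first coordinate of $y$ is $v$ plus a constant. Put $h=L+1$. As unknowns take $r$, the Taylor polynomials of degree $h$ of $y$ and of the $z_i$, and those of degree $h-1$ of the $a_i$. Their number is at most
\[
\dim R+n+(n-1)h+p(d+1)(h+1)+ph .
\]
Impose the first equations of \eqref{eq:arc} modulo $v^{h+1}$ and the last one modulo $v^h$. These are $pn(h+1)+nh$ equations.

To see that they are independent, note that the germs $(v,v')\mapsto(t_i(v)+v',x_i(v))$ are immersions at distinct points. Hence the Taylor polynomials of $g^r\circ z_i$ and of $\dot g^r\circ z_i$ in question can be prescribed freely. Moreover some $a_i(0)$ is non-zero, since $y'(0)\neq0$. The expected dimension is at most
\[
L-h-p\bigl((n-d-1)(h+1)-h\bigr)<0 .\qedhere
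\]
\end{proof}

\subsection{Trajectories}

From now on $g$ is as in Lemma~\ref{l:clusters}. Choose a smooth function $\chi\geq0$ on the Euclidean space containing $R\times N^\circ$ whose zero set is exactly $\Sigma$. Regarding $x\in M^\circ$ as a vector, define a map to a Euclidean space $\R^a$ by
\[
G(t,r,x)=\bigl(r,\ y,\ \chi(r,y)\,x\bigr),\qquad y=g^r(t,x).
\]
The last coordinate separates the tracks at all crossings that are not special. If $G(t,r,x)=G(t',r,x')$ with $x,x'\in K$, then $x$ and $x'$ are equal or linked.

Put $Z=G(P\times K)$, and let $\calV\subset\R^a\times\R^a$ be the compact set of pairs $(G,\partial G/\partial t)$ evaluated on $P\times K$. For $z\in\R^a$ let $\calC(z)$ be the convex hull of $0$ and of the vectors $\pm\xi$ with $(z,\xi)\in\calV$. A \emph{trajectory} is a Lipschitz path $\gamma$ with $\gamma'\in\calC(\gamma)$ almost everywhere. A priori a trajectory might drift along a locus where many tracks cross. The next lemma excludes this.

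\begin{lmm}\label{l:traj}
If $C$ is a cluster over $r$, a trajectory starting in $G(I\times\{r\}\times C)$ stays in this set.
\end{lmm}

\begin{proof}
Since $\calC=\{0\}$ outside the closed set $Z$, the trajectory $\gamma$ stays in $Z$. Its first coordinate is constant, so it lies in $Z_r=G(I\times\{r\}\times K)$. Let $y(v)$ be its second coordinate.

By Lemma~\ref{l:clusters}(ii), belonging to the same cluster over $r$ is a closed definable equivalence relation on $K$. Let $\pi$ be a continuous definable map from $K$ to a Euclidean space whose non-empty fibres are the clusters. The formula $\bar\pi(G(t,r,x))=\pi(x)$ defines a map on $Z_r$, which is continuous because $I\times K$ is compact. We show that each coordinate of $\bar\pi\circ\gamma$ has image of measure zero. Being continuous, it is then constant, which proves the lemma.

Where $\chi\neq0$, the last coordinate of $\R^a$ divided by $\chi$ is a smooth map. It sends $G(t,r,x)$ to $x$, so its differential annihilates $\calC$. Hence $\bar\pi\circ\gamma$ is locally constant on the open set of times at which $y\notin\Sigma_r$, and takes countably many values there.

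Over $\Sigma_r$ the map $\bar\pi$ is a definable function of $y$ alone. For $y\in\Sigma_r$ let $\Xi_y\subset T_yN$ be spanned by the vectors $\dot g^r(z)$, where $z\in I\times K$ and $g^r(z)=y$. Partition $\Sigma_r$ into finitely many cells $S$ such that
\begin{itemize}
\item $\bar\pi|_S$ is analytic;
\item the preimage of $S$ in $I\times K$ is the disjoint union of the images of analytic sections $z_i=(t_i,x_i)$, each $x_i$ taking values in one cell of $K$;
\item the dimensions of $\Xi_y$ and of $\Xi_y\cap T_yS$ are constant on $S$.
\end{itemize}
This is possible by induction on dimension. Indeed, by Lemma~\ref{l:clusters}(i) and cell decomposition, any non-empty definable subset of $\Sigma_r$ is a finite disjoint union of such cells and of a definable set of smaller dimension.

Now $\Xi\cap TS$ is an analytic vector bundle on $S$. Any non-zero vector in it is the velocity of an immersed analytic arc tangent to it. Since $\Xi$ has constant rank, a short piece of this arc and its lifts by the $z_i$ satisfy \eqref{eq:arc} with analytic coefficients. By Lemma~\ref{l:clusters}(iii) some $x_i$ is constant along the arc, and hence so is $\bar\pi$. Therefore $d(\bar\pi|_S)$ vanishes on $\Xi\cap TS$.

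Let $J$ be the set of times $v$ with $y(v)\in S$. Almost every $v\in J$ is not isolated in $J$ and satisfies $y'(v)\in\Xi_{y(v)}$. For such $v$ the vector $y'(v)$ is also tangent to $S$. Extend $\bar\pi|_S$ locally to a smooth map on the ambient space. Its composite with $y$ is locally Lipschitz and has zero derivative almost everywhere on $J$. So each coordinate of $\bar\pi\circ\gamma$ sends $J$ to a null set.
\end{proof}

The following lemma is proved in Appendix~\ref{a:cutoff}. It holds for any compact set $\calV\subset\R^a\times\R^a$.

\begin{lmm}\label{l:cutoff}
Let $Z_0\subset\R^a$ be a compact set that no trajectory leaves. For every neighbourhood of $Z_0$ there is a smooth function $\rho\colon\R^a\to[0,1]$, compactly supported in this neighbourhood and equal to $1$ on $Z_0$, such that $|d\rho_z(\xi)|\leq\frac12$ for all $(z,\xi)\in\calV$.
\end{lmm}

\subsection{Construction of the change of time}

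\begin{const}\label{const}
Let $\hat A\subset R\times K$ be the union of the clusters meeting $A$. By Lemma~\ref{l:clusters}(ii) it is a compact subset of $A^{[L]}$. The set $Z_0=G(I\times\hat A)$ is disjoint from the compact set $G\bigl(I\times((R\times K)\setminus O)\bigr)$, and by Lemma~\ref{l:traj} no trajectory leaves it. Choose $\rho$ as in Lemma~\ref{l:cutoff}, vanishing on the second set. Consider the equation
\begin{equation}\label{eq:time}
s=t+u(1-t)\bigl(1-\rho(G(s,r,x))\bigr).
\end{equation}
For $x$ in a neighbourhood of $K$, the right-hand side, as a function of $s$, is a contraction of $I$ with values in $[t,1]$. Let $\tau_u(t,r,x)$ be its fixed point. It is smooth by the implicit function theorem. Extend it to all $x\in M$ by interpolating with the function $t$ away from $K$.
\end{const}

\begin{proof}[Proof of Proposition~\ref{p:loc}]
Properties (a), (b) and (c) are immediate from \eqref{eq:time}. For (d), fix $u,t,r$. Write $\tau(x)=\tau_u(t,r,x)$ and $g'(x)=g^r(\tau(x),x)$, and let $C\subset K$ be bad for $g'$, with image $y$. The map $g'$ is the restriction of $g^r$ to the graph of $\tau$, so $(r,y)$ is special by \eqref{eq:order}. Thus $\chi(r,y)=0$, and on $C$ the function $\tau$ takes the single value
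\[
s_0=t+u(1-t)\bigl(1-\rho(r,y,0)\bigr).
\]

Let $x_0\in C$. In the ring of germs at $(s_0,x_0)$ of functions of $(s,x)$, let $\mathfrak I$ be the ideal generated by $(g^r)^*\mathfrak m_y$. The right-hand side of \eqref{eq:time} has the form $\Phi(s,x)=\sigma(g^r(s,x),x)$, where $\sigma$ is smooth and $\sigma(y,x)=s_0$ for all $x$. By Hadamard's lemma $\Phi-s_0\in\mathfrak I$, and therefore
\[
\mathfrak I+(s-\Phi)=\mathfrak I+(s-s_0).
\]
The function $s-\Phi$ has non-zero derivative in $s$, so it generates the ideal of the graph of $\tau$. Hence the quotient by the left-hand side is $Q_{x_0}(g')$. The quotient by the right-hand side is $Q_{x_0}(g^r(s_0,-))$. The two algebras are isomorphic, so $C$ is bad for $g^r(s_0,-)$.

Finally, suppose that $K$ meets $\partial M$. Tracks of interior points never meet tracks of boundary points, so the compact set $A^{[L+1]}$ misses $R\times\partial M$. Choose a spine $K'\subset K\setminus\partial M$ so large that $A^{[L+1]}$ misses $R\times K''$, where $K''$ is the closure of $K\setminus K'$. By compactness this persists under small perturbations. Carry out the argument above for $K'$. The tracks of $\hat A$ miss those of $R\times K''$, so we may require that $\rho(r,y,-)=0$ for $(r,y)$ near the latter tracks. Then we can take $\tau_u=t+u(1-t)$ near $K''$, in agreement with \eqref{eq:time}. The same formula holds near every point of $K$ that shares a fibre of $g'$ with a point of $K''$. This gives (c) on $K''$, and (d) for bad sets meeting $K''$.
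\end{proof}

\section{Multiple disjunction}\label{s:disj}

In this section we prove the geometric statement behind Main Theorem~\ref{th:main}. Let $K$ be a spine, and let $H_1,\dots,H_k$ be open subsets of $K$ whose closures are disjoint from each other and from $\partial M$. Put $H_S=\bigcup_{j\in S}H_j$ and
\[
P=I^k\times D^q,\qquad P_+=\{s\in P: s_j=1\text{ for some }j\}.
\]
Here $s_1,\dots,s_k$ are the $I^k$-coordinates of $s$. Put $\supp s=\{j:s_j\neq0\}$. For $0\leq j\leq k$, the \emph{tail} $s_{>j}\in I^{k-j}\times D^q$ is obtained by deleting $s_1,\dots,s_j$.

\begin{defi}\label{d:adm}
A family $f\colon P\times M\to N$ is \emph{admissible} if $f_s$ avoids $\Sg$ on $K\setminus H_{\supp s}$ for all $s\in P_+$, and avoids $\Sg$ on $K$ for all $s\in I^k\times\partial D^q$. It is \emph{complete} if in addition the first condition holds for all $s\in P$.
\end{defi}

\begin{thm}\label{th:disj}
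If $q\leq\lceil c_k(d)\rceil$, every admissible family is homotopic through admissible families to a complete one.
\end{thm}

We want to push each coordinate $s_j$ to $1$, except where this would allow a forbidden bad set through $H_j$. The first subsection describes the points at which pushing must stop, the second shows that no point is stopped in all $k$ directions, and the third carries out the deformation. Put $L=(k-1+q)+n$, in accordance with Section~\ref{s:loc}.

\subsection{Blocked points and chains}\label{ss:blocked}

A bad set may meet several of the $H_j$. We use a weight function to decide which of them is responsible for it. Choose smooth functions $\chi_j\geq0$ on $M$ with $\{\chi_j>0\}\cap K=H_j$, and put $w_0(s,x)=\sum_js_j\chi_j(x)$. By admissibility and Lemma~\ref{l:open}, there is $\eta>0$ such that $f$ and its small perturbations avoid $\Sg$ on $\{w_0\leq\eta\}\cap(P_+\times K)$. Replace $(f,w_0)$ by a small perturbation $(f,w)$, to be specified in Proposition~\ref{p:count}, with $f$ still admissible and $|w-w_0|<\eta/2$.

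\begin{defi}\label{d:blocked}
A point $(s,x)\in P_+\times\overline H_j$ is \emph{$j$-blocked} if the set
\[
\{(s,x'): x'\in K,\ f_s(x')=f_s(x),\ w(s,x')\leq w(s,x)\}
\]
contains a singular point of $f_s$ or has at least $\lambda$ elements. One such singular point, or $\lambda$ such elements, form a set of \emph{companions} of $(s,x)$. Let $\Delta_j$ be the set of $j$-blocked points and $\Delta_j^\eps$ its closed $\eps$-neighbourhood in $P\times K$.
\end{defi}

The set $\Delta_j$ is compact, because companions that collide in a limit do so at a singular point.

\begin{lmm}\label{l:blocked}
If $s\in P_+$ and $C\subset K$ is bad for $f_s$, there are $j\in\supp s$ and $x\in C\cap H_j$ with $(s,x)\in\Delta_j$.
\end{lmm}

\begin{proof}
Let $x$ maximize $w(s,-)$ on $C$. Some point of $C$ has $w_0>\eta$, so $w_0(s,x)>0$. Hence $x\in H_j$ for some $j\in\supp s$. The point $(s,x)$ is $j$-blocked by \eqref{eq:order}.
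\end{proof}

\begin{const}\label{const:W}
For $\eps\geq0$ we define subsets $B^\eps_j$ and $W^\eps_j$ of $P\times K$ by induction on $j$, starting from $W^\eps_0=P\times K$. An \emph{$\eps$-chain of level $j$} from $(v,x_0)$ is a sequence
\[
(a_1,x_0),\ (b_1,x_1),\ (a_2,x_1),\ \dots,\ (b_p,x_p),\ (a_{p+1},x_p),\qquad 0\leq p\leq L,
\]
of points of $W^\eps_{j-1}$ such that
\begin{itemize}
\item all the tails $(a_i)_{>j}$ and $(b_i)_{>j}$ equal $v$;
\item $\dist\bigl(f(a_i,x_{i-1}),f(b_i,x_i)\bigr)\leq2\eps$ for $1\leq i\leq p$;
\item the last point lies in $\Delta^\eps_j$.
\end{itemize}
Let $B^\eps_j$ be the set of $(s,x)$ such that $(s_{>j},x)$ is at distance $\leq\eps$ from a pair $(v,x_0)$ admitting such a chain, and put
\[
W^\eps_j=W^\eps_{j-1}\cap\bigl(\{s_j=1\}\cup B^\eps_j\bigr).
\]
\end{const}

Chains have bounded length, so one can pass to convergent subsequences of chains. By induction on $j$, these sets are compact and increase with $\eps$, and
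\begin{equation}\label{eq:limit}
\bigcap_{\eps>0}B^\eps_j=B^0_j,\qquad\bigcap_{\eps>0}W^\eps_j=W^0_j .
\end{equation}

\subsection{The dimension count}

\begin{pro}\label{p:count}
If $q\leq\lceil c_k(d)\rceil$, the perturbation $(f,w)$ can be chosen so that $B^0_1\cap\dots\cap B^0_k=\emptyset$.
\end{pro}

\begin{proof}
Suppose that $(s^*,x^*)$ lies in this intersection. We construct from it a solution of a system of negative expected dimension.

\medskip
{\bf Step 1: the graph.} A \emph{task} is a pair $(j,(s,x))$ with $(s,x)\in B^0_j$. To perform it, choose a shortest $0$-chain of level $j$ from $(s_{>j},x)$, and a set of companions for its last point. Add all these points to a set $\Gamma\subset P\times K$, and \emph{mark} the last point of the chain. Then, for every point $(a,x')$ of the chain and every $l<j$ with $a_l\neq1$, create the task $(l,(a,x'))$. This is possible because $(a,x')\in W^0_{j-1}$.

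Start with $\Gamma=\emptyset$ and the $k$ tasks $(j,(s^*,x^*))$. Levels decrease, so the process stops, and $|\Gamma|$ is bounded in terms of $k$ and $L$. Let $\Gamma_j$ be the set of points marked at level $j$. The sets $\Gamma_j$ are non-empty, and they are disjoint because the $\overline H_j$ are.

Regard $\Gamma$ as the edge set of a bipartite graph, in which $(s,x)$ joins $x\in K$ to $f(s,x)\in N$. Let $X\subset K$ and $Y\subset N$ be the two vertex sets. We claim the following.
\begin{itemize}
\item[(W1)] The graph is connected. A vertex in $Y$ has at least two edges, unless its only edge $(s,x)$ is a singular point of $f_s$.
\item[(W2)] For $(s,x)\in\Gamma$ and $1\leq l\leq k$, either $s_l=1$ or some point of $\Gamma_l$ has tail $s_{>l}$.
\item[(W3)] For some $(s,x)$ and some $l$, both alternatives in (W2) hold.
\end{itemize}
For (W1), each chain is a walk starting at $x^*$ or at a vertex added earlier. In a shortest chain $x_{i-1}\neq x_i$, so $(a_i,x_{i-1})$ and $(b_i,x_i)$ are distinct edges at one vertex of $Y$. The last point of a chain comes with its companions.

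For (W2), let $(s,x)$ be added while performing the task $(j,(s',x'))$. Companions have the same parameter as the marked point, so we may assume that $(s,x)$ is a point of the chain. For $l<j$, use the task created at level $l$. For $l=j$, use the marked point. For $l>j$ the statement depends only on $s_{>j}=s'_{>j}$. It then follows by induction if $(s',x')$ was added earlier, and from the initial task of level $l$ if $(s',x')=(s^*,x^*)$.

For (W3), let $(s,x)$ be marked in the initial task of level $1$. Since $s\in P_+$, one has $s_l=1$ for some $l$. Also $s_{>l}=s^*_{>l}$, which is the tail of the point marked in the initial task of level $l$.

\medskip
{\bf Step 2: unknowns.} A \emph{block} is a maximal set of points of $\Gamma$ with the same parameter $s$ and the same image in $N$. Let $b$ be the number of blocks, and put
\[
\mu=\sum_j|\Gamma_j|\geq k,\qquad e=|\Gamma|-|Y| .
\]
The graph is connected and $X$ meets every $\overline H_j$, so
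\begin{equation}\label{eq:e}
k\leq|X|\leq e+1 .
\end{equation}
The points of $X$ therefore cost at most $d(e+1)$ unknowns.

Let $\calN_l$ be the set of tails $s_{>l}$ of points of $\Gamma$. Then $|\calN_k|=1$ and $|\calN_0|\leq b$. An element of $\calN_{l-1}$ is determined by its image in $\calN_l$ and its first coordinate. Let $u_l$ be the number of elements of $\calN_{l-1}$ whose first coordinate is $1$; these cost no unknown. By (W2), $|\calN_l|\leq u_l+|\Gamma_l|$ for $1\leq l\leq k$, and by (W3) at least one of these inequalities is strict. Hence the number of unknowns needed for all the parameters is
\begin{equation}\label{eq:par}
q+\sum_{l=1}^k\bigl(|\calN_{l-1}|-u_l\bigr)=q+|\calN_0|-1+\sum_{l=1}^k\bigl(|\calN_l|-u_l\bigr)\leq q+b+\mu-2 .
\end{equation}

\medskip
{\bf Step 3: equations.} The coincidences among the values of $f$ on $\Gamma$ give $ne$ equations. To each block $\beta$ we assign $\nu_\beta$ further equations. Let $\beta$ have $r$ points, of which $\mu_\beta$ are marked. Put
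\[
\kappa=2-\tfrac4\lambda\in[0,1],\qquad\delta_\beta=2r-(1+\mu_\beta-\nu_\beta)-\kappa\mu_\beta .
\]
\begin{itemize}
\item If $\beta$ contains a singular point, this gives $\nu_\beta\geq n-m+1\geq3$ equations. Then $\delta_\beta\geq2r+2-(1+\kappa)r\geq2$.
\item If $\beta$ contains a marked point but no singular point, take a marked point at which $w$ is smallest. It has $\lambda$ companions in $\beta$. Suppose that $i$ of them have strictly smaller weight. These are unmarked, so $\mu_\beta\leq r-i$. The other $\lambda-i$ have equal weights, which gives $\nu_\beta\geq\lambda-i-1$ equations. Hence $1+\mu_\beta-\nu_\beta\leq r-\lambda+2$. Since $r\geq\lambda$, we get
\[
\delta_\beta\geq(1-\kappa)r+\lambda-2\geq(2-\kappa)\lambda-2=2 .
\]
\item Otherwise $\mu_\beta=0$. We take $\nu_\beta=0$, and $\delta_\beta=2r-1$.
\end{itemize}
By (W1), the sum of the $\delta_\beta$ over the blocks at any vertex of $Y$ is at least $2$. Summing over $Y$ and writing $\nu=\sum_\beta\nu_\beta$, we obtain
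\begin{equation}\label{eq:blocks}
b+\mu-\nu\leq2e-\kappa\mu .
\end{equation}
All these equations are independent. They concern, respectively, the values of $f$, the differentials of $f$, and the values of $w$, at distinct points of $P\times M$.

\medskip
{\bf Step 4: conclusion.} By \eqref{eq:e}, \eqref{eq:par}, \eqref{eq:blocks} and $n-d\geq2$, the expected dimension is at most
\begin{align*}
(q+b+\mu-2)+d(e+1)-ne-\nu&\leq q-2+d-(n-d-2)e-\kappa\mu\\
&\leq q-2+d-(n-d-2)(k-1)-\kappa k\\
&=q-1-c_k(d)<0 .
\end{align*}

Every point of $X$ is joined to $\bigcup_j\overline H_j$ by at most $L+1$ steps, where a step joins $x$ to $x'$ if $f(P\times\{x\})$ meets $f(P\times\{x'\})$. No step joins an interior point to a boundary point. By compactness there is a spine $K'\subset K\setminus\partial M$ containing $X$ for every sufficiently small perturbation. The systems above then depend only on the combinatorial type of $\Gamma$ and on choices of cells of $K'$, ranks and charts. Choose $(f,w)$ by Lemma~\ref{l:generic} so that none of them has a solution.
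\end{proof}

\subsection{The deformation}

\begin{proof}[Proof of Theorem~\ref{th:disj}]
By Proposition~\ref{p:count} and \eqref{eq:limit}, we can fix $\eps>0$ such that $\bigcap_jB^\eps_j=\emptyset$ and the sets $\Delta^\eps_j$ miss $P\times\partial M$. Then
\begin{equation}\label{eq:Wk}
W^\eps_k\subset P_+\times K .
\end{equation}
Let $E\subset P\times K$ be the compact set
\[
E=\Bigl((P_+\times K)\setminus\bigcup_l\bigl\{(s,x): s_l>0,\ x\in H_l,\ \dist((s,x),\Delta_l)<\eps\bigr\}\Bigr)\ \cup\ \bigl(I^k\times\partial D^q\times K\bigr).
\]
By Lemma~\ref{l:blocked} and admissibility, $f$ avoids $\Sg$ on $E$.

We consider pairs $(g,\Theta)$, where $g$ is a family and $\Theta(t,x)=(\theta(t,x),x)$ is a continuous self-map of $P\times K$. We require, for some $0\leq j\leq k$, that
\begin{itemize}
\item[(1)] $\theta(t,x)_{>j}=t_{>j}$, and for every $l$ one has $\theta(t,x)_l\geq t_l$, with equality if $\Theta(t,x)\in\Delta^\eps_l$;
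\item[(2)] $\dist(g,f\circ\Theta)<\eps$ on $P\times K$;
\item[(3)] $g$ avoids $\Sg$ on $\Theta^{-1}(E)$.
\end{itemize}
Note that (2) and (3) survive small perturbations of $g$ with $\Theta$ fixed.

These conditions imply that $g$ is admissible, and that it is complete if $\theta$ takes values in $P_+$. Indeed, let $x\in K\setminus H_{\supp t}$ and $\theta(t,x)\in P_+$. If $\Theta(t,x)$ were not in $E$, then for some $l$ we would have $x\in H_l$, $\theta(t,x)_l>0$ and $\Theta(t,x)\in\Delta^\eps_l$. By (1) this gives $t_l>0$, a contradiction. So $(t,x)\in\Theta^{-1}(E)$. It remains to note that, by (1), $\Theta$ preserves both $P_+\times K$ and $I^k\times\partial D^q\times K$.

By \eqref{eq:Wk}, it is therefore enough to construct a path of such pairs from $(f,\mathrm{id})$ which reaches, for $j=0,1,\dots,k$ in turn, a pair satisfying (1)--(3) and
\begin{itemize}
\item[(4)] the image of $\Theta$ lies in $W^\eps_j$.
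\end{itemize}

Suppose that $(g,\Theta)$ satisfies (1)--(4) for $j-1$. Write $P=I\times R$, where $I$ is the $j$-th factor. Let $A$ be the image of $\Theta^{-1}(\Delta^\eps_j)$ in $R\times K$. Perturb $g$ as in Proposition~\ref{p:loc}, keeping (2) and (3). Apply that proposition with $O$ the open $\eps$-neighbourhood of $A^{[L]}$. Let $\Psi_u$ be the self-map of $P\times M$ that replaces the $j$-th coordinate by $\tau_u$, and consider the path
\[
(g\circ\Psi_u,\ \Theta\circ\Psi_u),\qquad 0\leq u\leq1 .
\]

Condition (2) is clearly preserved, and (3) is preserved by property (d). Given (a), the only part of (1) that needs an argument is the equality for $l=j$. If $\Theta\Psi_u(t,x)\in\Delta^\eps_j$, then $\Psi_u(t,x)$ projects into $A$. So does $(t,x)$, which has the same projection. By (b), $\Psi_u$ does not change the $j$-th coordinate of $(t,x)$, and $\Theta$ never changes this coordinate.

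Finally we check (4) for $u=1$. Let $(s,x)=\Theta\Psi_1(t,x)$, which lies in $W^\eps_{j-1}$, and suppose that $s_j\neq1$. By (c), the projection of $(t,x)$ is within $\eps$ of a point $(r,x_0)\in A^{[L]}$. Hence there is a sequence
\[
(a_1,x_0),\ (b_1,x_1),\ \dots,\ (b_p,x_p),\ (a_{p+1},x_p),\qquad p\leq L,
\]
with all parameters in $I\times\{r\}$, with $g(a_i,x_{i-1})=g(b_i,x_i)$, and with last point in $\Theta^{-1}(\Delta^\eps_j)$. By (1), (2) and (4) for $j-1$, its image under $\Theta$ is an $\eps$-chain of level $j$. Since $s_{>j}=t_{>j}$, we conclude that $(s,x)\in B^\eps_j$. This proves (4) and completes the induction.
\end{proof}

\section{Proof of Main Theorems~\ref{th:main} and~\ref{th:tangency}}

In the first subsection we pass from spines to handlebodies. The second completes the proof of Main Theorem~\ref{th:main}, the third deduces its two consequences, and the last treats self-tangencies.

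\subsection{Excision estimates}

Let $U$ be as in Main Theorem~\ref{th:main} and let $V$ be the compact handlebody of which it is the interior. We arrange that the $d$-handles $D^d\times D^{m-d}$ are attached last and disjointly. A \emph{cocore} is a subset $\{a\}\times D^{m-d}$ of such a handle, with $a\in\Int D^d$.

\begin{pro}\label{p:excision}
Let $k\geq2$ and let $A_1,\dots,A_k$ be disjoint sets, each a finite union of cocores. Then the cube $S\mapsto F\bigl(U\setminus\bigcup_{j\in S}A_j\bigr)$ is $c_k(d)$-cartesian.
\end{pro}

We need a smooth form of cellular approximation, proved in Appendix~\ref{a:skeleton}. By \cite{Hironaka}, for every $\eta>0$ the manifold $M^\circ$ has a locally finite subanalytic triangulation whose open simplices are analytically embedded and have diameter $<\eta$. Let $K_i$ be the union of its $i$-skeleton with $\partial M$.

\begin{lmm}\label{l:skeleton}
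Let $\Lambda\subset M$ be compact, with $\Lambda\setminus\partial M$ a finite union of submanifolds of dimension $\leq d$. For every neighbourhood of $K_d$ there is an ambient isotopy of $M$, stationary near $\partial M$ and moving points by at most $2m\eta$, that carries $\Lambda$ into this neighbourhood.
\end{lmm}

\begin{proof}[Proof of Proposition~\ref{p:excision}]
Let $H_j\subset H'_j$ be two open tubular neighbourhoods of $A_j$ in $V$, each a union of sets of the form $(\text{open ball})\times D^{m-d}$, with $\overline H_j\subset H_j'$ and with the $\overline{H'_j}$ disjoint. (For $d=0$ both equal $A_j$.) Let $V^+$ be $V$ with an open external collar on its frontier. For compact $B\subset V$, let $\calX(B)$ be the space of maps $V^+\to N$ that avoid $\Sg$ on $B$.

Restriction from all maps on $V^+$ to all germs of maps along $V\setminus H_S$ is a fibration. By Lemma~\ref{l:open}, $\calX(V\setminus H_S)$ is the preimage of the space of germs avoiding $\Sg$. By isotopy invariance the latter space is equivalent to $F(U\setminus\bigcup_{j\in S}A_j)$, naturally in $S$. The cube of all germs is cartesian, as $k\geq2$. So it suffices to show that $S\mapsto\calX(V\setminus H_S)$ is $c_k(d)$-cartesian. This cube maps to the corresponding cube for $H'$ by a termwise equivalence.

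The homotopy limit of this cube of inclusions is the space of maps $\phi$ on $I^k$ with $\phi(t)\in\calX(V\setminus H_{\supp t})$, and it is equivalent to $\calX(V)$. The homotopy limit over $S\neq\emptyset$ is the space of such maps defined on the union of the faces $t_j=1$. Consider a $D^q$-family in the second space which over $\partial D^q$ consists of constant maps to $\calX(V)$, where $q\leq\lceil c_k(d)\rceil$. Extend it over $I^k$ by a retraction and smooth it. This gives a family $f$ that is admissible for $(V,H)$, in the sense of Definition~\ref{d:adm} with $V$ in place of $K$. It is enough to deform $f$, through families admissible for $(V,H')$, to one that is complete for $(V,H')$.

Let $\Lambda\subset U$ be the union of $\partial M$ and the descending manifolds of the handles. For every neighbourhood of $\Lambda$ there is an isotopy of embeddings $V\to V$ which starts at the identity, is stationary near $\partial M$, sends each $V\setminus H'_j$ to itself, and ends inside this neighbourhood. To get it, shrink the $d$-handles towards their cores, and compress the lower handlebody by an isotopy supported away from the $H'_j$.

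Choose $\eta$ so that $(2m+2)\eta$ is smaller than the distances from $\Lambda$ to $M\setminus U$ and from each $H_j$ to $V\setminus H'_j$. Triangulate as above, and let $K$ be the union of $\partial M$ and the closed simplices of dimension $\leq d$ contained in $V$. This is a spine, and it agrees with $K_d$ near the $2m\eta$-neighbourhood of $\Lambda$. By Theorem~\ref{th:disj} there is a homotopy $f^u$ from $f$, admissible for $(K,H\cap K)$ and ending in a complete family. By Lemma~\ref{l:open}, all these conditions hold with $K$ replaced by a neighbourhood $O$ of $K$ in $V$.

Use Lemma~\ref{l:skeleton} to carry $\Lambda$ into $O$, and precede this isotopy by a compression of $V$ into a sufficiently small neighbourhood of $\Lambda$. We obtain an isotopy of embeddings $e_v\colon V\to V$, stationary near $\partial M$, with
\[
e_0=\mathrm{id},\qquad e_v(V\setminus H'_j)\subset V\setminus H_j,\qquad e_1(V)\subset O .
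\]
Extend it to $V^+$. The homotopy $f\circ e_v$ followed by $f^u\circ e_1$ is the required deformation.
\end{proof}

\subsection{Main Theorem~\ref{th:main}}\label{ss:main}

What remains is the induction of \cite[Theorem~2.3]{GW}. We recall it, to make clear that it uses only the cubes of Proposition~\ref{p:excision}. The functor $F$ is isotopy invariant. Hence $T_kF$ is isotopy invariant and polynomial of degree $\leq k$, and it agrees with $F$ on a collar together with at most $k$ discs \cite[Lemma~3.8, Theorem~4.1 and Section~10]{Weiss}.

\medskip
{\bf The case $d=0$.} Here $U$ is a collar together with finitely many discs. For a set $S$ of these discs let $U_S$ be their union with the collar, and put $J_i=\holim_{|S|\leq i}F(U_S)$. The map $J_i\to J_{i-1}$ is a homotopy pullback of the product, over $|S|=i$, of the maps
\[
F(U_S)\to\holim_{S'\subsetneq S}F(U_{S'}).
\]
For $i\geq2$ these are $c_i(0)$-connected by Proposition~\ref{p:excision}. So $F(U)\to J_k$ is $c_{k+1}(0)$-connected. The same argument applied to $T_kF$ gives $T_kF(U)\simeq J_k$.

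\medskip
{\bf Induction step.} For $d>0$, choose $k+1$ distinct cocores in each $d$-handle, and let $A_j$ be the union of the $j$-th ones. Put $U_S=U\setminus\bigcup_{j\in S}A_j$. For $S\neq\emptyset$, this set is isotopy equivalent to the interior of a handlebody with handles of index $\leq d-1$. By induction, $F(U_S)\to T_kF(U_S)$ has connectivity $c_{k+1}(d-1)=c_{k+1}(d)+k+1$. The poset of non-empty $S$ has dimension $k$, so the second map in
\[
F(U)\longrightarrow\holim_{S\neq\emptyset}F(U_S)\longrightarrow\holim_{S\neq\emptyset}T_kF(U_S)\simeq T_kF(U)
\]
is $(c_{k+1}(d)+1)$-connected \cite[Proposition~1.22]{G92}. The first map is $c_{k+1}(d)$-connected by Proposition~\ref{p:excision}. This proves the estimate.

The estimate tends to infinity with $k$. The last assertion follows by taking $U=M$ and $d=m$, and using Example~\ref{ex:emb}.\hfill$\square$

\subsection{Theorems~\ref{th:deloop} and~\ref{th:finite}}

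The result of Ducoulombier and Turchin \cite[Section~1.4 and Main Theorem~1]{DT}, which builds on \cite{Turchin}, is that for every closed multisingularity $\Sg$, contact-invariant or not,
\begin{equation}\label{eq:DT}
T_\infty\Map^\Sg_\partial(D^m,D^n)\simeq\Omega^m\Bimod^h_{\calB_m}\bigl(\calB_m,\Map^\Sg(\sqcup_\bullet D^m,D^n)\bigr),
\end{equation}
and that likewise $T_\infty\overline{\Imm}{}^{(\ell)}_\partial(D^m,D^n)\simeq\Omega^m\Bimod^h_{\calB_m}(\calB_m,\calB^{(\ell)}_n)$.

\begin{proof}[Proof of Theorem~\ref{th:deloop}]
The first equivalence is \eqref{eq:DT} combined with Main Theorem~\ref{th:main}. For the second, apply Main Theorem~\ref{th:main} to both $\Imm^{(\ell)}_\partial$ and $\Imm_\partial$, and use that $T_\infty$ commutes with homotopy fibres.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:finite}]
Consider the class of spaces all of whose homotopy groups $\pi_i$, $i\geq1$, are polycyclic at every basepoint. By the Mayer--Vietoris sequence it is closed under homotopy pullbacks. The value of $F=\Imm^{(\ell)}(-,\R^n)$ on $j$ discs is equivalent to the product of the non-$\ell$-equal configuration space of $j$ points in $\R^n$ with $j$ copies of the Stiefel manifold $V_m(\R^n)$ \cite{AS2}. These factors are simply connected and of finite type, so the value lies in the class. The induction of Subsection~\ref{ss:main} builds $T_kF(M)$ from such values by finitely many homotopy pullbacks. By Main Theorem~\ref{th:main}, each homotopy group of $F(M)$ is a homotopy group of some $T_kF(M)$.
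\end{proof}

\subsection{Main Theorem~\ref{th:tangency}}

Let $F$ be as in Main Theorem~\ref{th:tangency}. Having a singular point or a non-transverse double point is a closed multisingularity in the sense of \cite{DT}. By \eqref{eq:DT}, $T_\infty F(D^m)$ is equivalent to a loop space, so its fundamental group at every basepoint is abelian. We find a basepoint at which $\pi_1F(D^m)$ is not.

For $f\in F(D^m)$, the set of unordered pairs of distinct points with the same image is finite. By transversality, these sets form a covering space over any compact family in $F(D^m)$. Take $f\in F(D^m)$ with exactly one double point \cite{Whitney}. Inserting a copy of $f$ in each of three little discs defines a map
\[
\calB_m(3)/\Sigma_3\longrightarrow F(D^m).
\]
Each of the resulting immersions has three double points, one for each disc. Since $m\geq2$, the space $\calB_m(3)$ is connected, so the monodromy of the covering is the whole symmetric group $\Sigma_3$. Thus the fundamental group of $F(D^m)$ at such an immersion surjects onto $\Sigma_3$.\hfill$\square$

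\appendix

\section{Appendix}

\subsection{Proof of Lemma~\ref{l:cutoff}}\label{a:cutoff}

Let $\Omega$ be an open neighbourhood of $Z_0$ with compact closure inside the given one. For $\delta>0$, let $\calC_\delta(z)$ be the closed $\delta$-neighbourhood of the convex hull of $\bigcup_{|z'-z|\leq\delta}\calC(z')$. Let $h_\delta(z)$ be the infimum of the durations of Lipschitz paths $\gamma$ from $Z_0$ to $z$ with $\gamma'\in\calC_\delta(\gamma)$ almost everywhere. This function vanishes on $Z_0$ and is $1/\delta$-Lipschitz.

We claim that $h_\delta\geq6$ outside $\Omega$ when $\delta$ is small. Otherwise there are $\delta_i\to0$ and corresponding paths $\gamma_i\colon[0,6]\to\R^a$ from $Z_0$ to the complement of $\Omega$. They are uniformly Lipschitz, so we may assume that they converge uniformly to a path $\gamma$. Fix a time $v$ and $\eta>0$. Since $\calV$ is compact, for large $i$ the velocities of $\gamma_i$ on a fixed interval around $v$ lie in the closed $\eta$-neighbourhood of $\calC(\gamma(v))$. This set is convex and closed, so it contains the difference quotients of $\gamma$ on that interval. Hence $\gamma$ is a trajectory. It leaves $Z_0$, a contradiction.

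Fix such a $\delta$. If $(z,\xi)\in\calV$ and $|z'-z|\leq\delta/2$, then $|h_\delta(z'+v\xi)-h_\delta(z')|\leq|v|$ for small $v$. Convolution with a sufficiently concentrated mollifier therefore gives a smooth function $h$ with $|h-h_\delta|\leq1$ and $|dh_z(\xi)|\leq1$ on $\calV$. Put $\rho=\varphi\circ h$, where $\varphi\colon\R\to[0,1]$ is smooth, equals $1$ on $(-\infty,1]$, vanishes on $[5,\infty)$, and satisfies $|\varphi'|\leq\frac12$.\hfill$\square$

\subsection{Proof of Lemma~\ref{l:skeleton}}\label{a:skeleton}

We show by descending induction on $i\geq d$ that $\Lambda$ can be carried into any neighbourhood of $K_i$, moving points by at most $2(m-i)\eta$. This is trivial for $i=m$. Assume it for some $i>d$, and let $O$ be an open neighbourhood of $K_{i-1}$.

Since $M\setminus O$ is a compact subset of $M^\circ$, only finitely many open $i$-simplices $\sigma\cong\R^i$ are not contained in $O$. In each of them choose a closed ball $b$ such that the compact set $\sigma\setminus O$ lies in the interior of $\frac12b$. Thicken these balls to disjoint tubes $b\times D^{m-i}\subset M^\circ$ of diameter $<2\eta$, which meet $K_i$ only in $b\times0$ and satisfy $(b\setminus\Int\frac12b)\times D^{m-i}\subset O$.

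The part of $O$ outside the tubes, together with the half-tubes $b\times\frac12D^{m-i}$, is a neighbourhood of $K_i$. Carry $\Lambda$ into it. Since $i>d$, Sard's theorem shows that the part of $\Lambda$ in a tube projects to a compact subset of $b$ missing a small ball in $\frac12b$. Take an isotopy of $b$, supported in its interior, that expands this small ball over $\frac12b$. Apply it on the half-tube and damp it out in the rest of the tube. This carries $\Lambda$ into $O$.\hfill$\square$

\end{document}
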